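\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\one{\mathbf{1}}
\newcommand\bfe{\mathbf{e}}
\newcommand\av[1]{\langle #1\rangle}

\begin{document}

\title[Volterra's system with diffusion]{Boundedness, spreading and permanence in Volterra's predator-prey system with diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Volterra's original predator-prey system with diffusion on $\R^N$. The prey has no carrying capacity, and the kinetics have closed orbits of every amplitude. For all dimensions, rates and diffusion coefficients, we first prove that solutions with bounded and uniformly positive initial data remain bounded and uniformly positive. We then turn to compactly supported data. We show that the solution is bounded, and that both species spread with a single front, located at $2t-\frac{N+2}{2}\ln t+O(1)$ in the natural units of the prey. Behind the front, both densities are eventually confined between two positive constants which do not depend on the initial data. Thus the invasion is permanent, although the kinetic system is not. The main tool is a mean value inequality for Volterra's entropy, which we derive from the monotonicity of the period of the cycles.
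\end{abstract}

\maketitle

\section{Introduction}

The first questions about a spatial model of interacting populations are whether the densities stay bounded, whether the species survive, and how fast they spread. For predator-prey systems in an unbounded habitat, the available answers assume that the prey limits its own growth. In this paper we ask whether predation alone can regulate a prey which would otherwise grow exponentially.

For a single species, the reference model is the Fisher-KPP equation
\[
u_t=\Delta u+u(1-u),\quad x\in\R^N,\ t>0 .
\]
Nontrivial nonnegative solutions with compactly supported data spread with speed $2$ \cite{AW}. More precisely, their front stays within a bounded distance of the sphere of radius
\be\label{m}
m(t):=2t-\frac{N+2}{2}\ln t .
\ee
This is due to Bramson \cite{Br} for $N=1$ and to G\"artner \cite{Ga} in general; PDE proofs were given in \cite{HNRR,Du15}.

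Predator-prey systems have no comparison principle. Traveling waves were constructed by Dunbar \cite{Dun}. Spreading speeds for compactly supported data were obtained by Ducrot, Giletti and Matano \cite{DGM}, whose work is the closest to ours, and shifting habitats were treated in \cite{CGG,Jin}. In \cite{DGM,CGG,Jin} the prey has a carrying capacity, and the resulting a priori bounds supply the compactness on which the proofs rest. The fronts are located there up to $o(t)$. The effect of the predator on the logarithmic delay is raised as a question in \cite{DGM}, and the delay for such systems is listed as open in \cite{Jin}.

Without an invariant region, boundedness on the whole space is itself a problem when the diffusion coefficients differ. On bounded domains, uniform bounds are known for all quadratic systems which dissipate mass \cite{FMT}. On $\R^N$, the total mass or entropy of a bounded solution is infinite in general. Time-uniform bounds are known for thermo-diffusive systems \cite{LRR,Wa}, where one component obeys a maximum principle, and for the reaction $\mathcal A\rightleftharpoons2\mathcal B$ \cite{GS}, which is cooperative.

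We consider the oldest predator-prey model, that of Volterra \cite{Vo}, with diffusion:
\[
u_t=d_1\Delta u+u(r_1-a_1v),\qquad v_t=d_2\Delta v+v(-r_2+a_2u).
\]
Here $u$ is the prey, $v$ is the predator, and all coefficients are positive. After a rescaling, with $d=d_2/d_1$ and $\gamma=r_2/r_1$, it becomes
\be\label{pp}
\begin{cases}
u_t=\Delta u+u(1-v), & x\in\R^N,\ t>0,\\
v_t=d\Delta v+\gamma v(u-1), & x\in\R^N,\ t>0.
\end{cases}
\ee
This system was used by Dubois \cite{Dub} to model the growth of plankton patches. In a bounded domain with no-flux conditions it has been understood since the 1970s: solutions are bounded and become spatially homogeneous, and they may keep oscillating \cite{Ro76,MN,Al}. On $\R^N$, neither component obeys a maximum principle, and the kinetics do not damp large oscillations. To our knowledge, it was not known whether solutions stay bounded when $d\ne1$, nor, for any $d$, whether compactly supported data give a bounded solution. We answer both questions, and we describe the invasion in the second case.

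\section{Main results}

Throughout, $N\ge1$, $d>0$ and $\gamma>0$ are arbitrary. We supplement \eqref{pp} with
\be\label{ic}
u(x,0)=u_0(x),\quad v(x,0)=v_0(x),\quad x\in\R^N,
\ee
where $u_0,v_0$ are nonnegative, bounded and continuous. The solution is global and bounded on finite time intervals, because
\be\label{crude}
u\le e^t\|u_0\|_\infty,\qquad v\le\|v_0\|_\infty\exp(\gamma e^t\|u_0\|_\infty).
\ee
If $u_0,v_0\not\equiv0$, it is smooth and positive for $t>0$.

\subsection{Boundedness: uniformly positive data}

\begin{theorem}\label{th:bdd}
For each $M\ge1$ there is $C=C(M,N,d,\gamma)$ such that, if $M^{-1}\le u_0,v_0\le M$, then the solution of \eqref{pp} and \eqref{ic} satisfies
\[
C^{-1}\le u(x,t),\,v(x,t)\le C\quad\text{for all }x\in\R^N,\ t\ge0 .
\]
\end{theorem}

Boundedness of the data alone is not enough. If $u_0\equiv1$ and $v_0$ has compact support, then $v(x,t)\to0$ as $|x|\to\infty$, and $\|u(\cdot,t)\|_\infty=e^t$.

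Two-sided bounds on $u$ and $v$ amount to an upper bound on Volterra's entropy
\[
H:=\gamma(u-1-\ln u)+(v-1-\ln v)\ge0 .
\]
When $d=1$, $H$ is a subsolution of the heat equation and Theorem~\ref{th:bdd} is immediate. This fails for $d\neq1$, but a mean value inequality survives at all large scales.

\begin{theorem}\label{th:mv}
There is a function $\Psi:[1,\infty)\to(0,\infty)$, depending only on $N,d,\gamma$, with the following property. Let $R,M\ge1$, and let $(u,v)$ be a smooth positive solution of the equations \eqref{pp} in $\overline{B_R(x_0)}\times[t_0-R^2,t_0]$. If
\[
\int_{B_R(x_0)}H(x,t)\,dx\le MR^N\quad\text{for all }t\in[t_0-R^2,t_0],
\]
then $H(x_0,t_0)\le\Psi(M)$.
\end{theorem}

The point is that $\Psi$ does not depend on $R$. The mechanism is that cycles of different amplitudes have different periods. A spatial variation of the amplitude therefore creates a growing gradient of the phase, which dissipates entropy. Since little entropy can be dissipated, the amplitude must be almost constant on large balls.

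\subsection{Spreading behaviours: compactly supported data}

We now consider the invasion of an empty habitat. Recall $m(t)$ from \eqref{m}, and set $\mu:=\min\{1/2,1/d\}$.

\begin{theorem}\label{th:front}
Let $u_0,v_0$ be nontrivial and compactly supported, and let $(u,v)$ solve \eqref{pp} and \eqref{ic}. Then there is $C>0$ such that
\[
u(x,t)+v(x,t)\le C\min\big\{1,e^{-\mu(|x|-m(t))}\big\}\quad\text{for all }x\in\R^N,\ t\ge1,
\]
and, for every $A>0$,
\[
\inf\big\{\min\{u(x,t),v(x,t)\}:\ t\ge1,\ |x|\le m(t)+A\big\}>0 .
\]
\end{theorem}

In the original variables, both species spread with speed $2\sqrt{d_1r_1}$. In contrast with the slow predator regime of \cite{DGM}, the predator stays within a bounded distance of the prey's front, however slowly it diffuses. It does not change the logarithmic delay either.

The constants in Theorem~\ref{th:bdd} must depend on the data, since homogeneous cycles of every amplitude exist. An invasion, on the other hand, forgets the size of the data.

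\begin{theorem}\label{th:perm}
There is $\kappa=\kappa(N,d,\gamma)>0$ such that every solution as in Theorem~\ref{th:front} satisfies
\[
\limsup_{t\to\infty}\ \sup_{x\in\R^N}\max\{u,v\}\le\frac1\kappa,\qquad
\liminf_{t\to\infty}\ \inf_{|x|\le m(t)-A}\min\{u,v\}\ge\kappa,
\]
for some $A>0$ depending on $(u_0,v_0)$.
\end{theorem}

\begin{remark}
If $u\le U$ for all large $t$, with $U>1$, then $v$ spreads at most with speed $2\sqrt{d\gamma(U-1)}$. By Theorem~\ref{th:front}, it follows that $\limsup_{t\to\infty}\sup_xu\ge1+1/(d\gamma)$. So $\kappa$ has to depend on $d$ and $\gamma$. We do not decide whether the solution converges to $(1,1)$ far behind the front.
\end{remark}

Several of our tools are classical. Localized entropy balances on unbounded domains are used in \cite{GS}. The iteration over scales with summable errors is in the spirit of Campanato's method and of \cite{AL}. The study of the leading edge through a linear problem with a moving Dirichlet boundary comes from \cite{Ga,HNRR}. Passing to entire solutions in order to obtain constants independent of the data is the strategy of \cite{DGM}, also used in \cite{CGG}.

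\medskip
\noindent\textbf{Plan of the paper.} Theorems~\ref{th:bdd} and \ref{th:mv} are proved in \S3. In \S4 we locate the front and prove Theorem~\ref{th:front}. In \S5 we obtain a universal bound for the entire solutions which appear at the front, and we deduce Theorem~\ref{th:perm}. The letters $c,C$ denote positive constants which may change from line to line and may always depend on $N,d,\gamma$.

\section{Boundedness: uniformly positive data}

For a positive solution, set $p=\ln u$, $q=\ln v$ and $X=(p,q)$. Then
\be\label{pq}
p_t=\Delta p+|\nabla p|^2+1-v,\qquad q_t=d(\Delta q+|\nabla q|^2)+\gamma(u-1).
\ee
Let $g(s)=e^s-1-s$ and $V(X)=\gamma g(p)+g(q)$, so that $H=V(X)$. A direct computation gives
\be\label{ent}
H_t=\Delta G-\gamma|\nabla p|^2-d|\nabla q|^2,\qquad G:=\gamma g(p)+dg(q).
\ee
Moreover,
\be\label{equiv}
0\le G\le CH,\qquad c(u+v+|X|)\le1+H\le C(u+v+|X|).
\ee

\subsection{An estimate at unit scale}

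Write $Q_r=B_r\times[-r^2,0]$. We use the local maximum principle for the heat equation (see \cite{Li}): if $w\ge0$ is a continuous weak subsolution of $w_t\le a\Delta w+\lambda r^{-2}w$ in $Q_r$, then
\[
w(0,0)\le C(N,a,\lambda)\,r^{-N}\sup_{-r^2\le t\le0}\int_{B_r}w(x,t)\,dx .
\]

\begin{lemma}\label{unit}
If $M\ge1$ and $\int_{B_1}H\,dx\le M$ for all $t\in[-1,0]$, then $H(0,0)\le CM^{1+N/2}$.
\end{lemma}

\begin{proof}
By \eqref{equiv}, $\int_{B_1}(u+v+|X|)\,dx\le CM$. Since $u_t\le\Delta u+u$, we get $u\le CM$ in $Q_{3/4}$. Then $v_t\le d\Delta v+CMv$ in $Q_{3/4}$. Using cylinders of radius $M^{-1/2}/4$, we get $v\le M_1:=CM^{1+N/2}$ in $Q_{1/2}$. By \eqref{pq}, the functions $(-p-M_1(t+1))_+$ and $(-q-\gamma(t+1))_+$ are subsolutions of heat equations in $Q_{1/2}$. Hence $-p(0,0)$ and $-q(0,0)$ are at most $CM^{1+N/2}$.
\end{proof}

\subsection{The kinetic flow}

Let $\Phi_s$ be the flow on $\R^2$ of the vector field
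\[
b(p,q)=\big(1-e^q,\ \gamma(e^p-1)\big)=(-V_q,V_p).
\]
For $h>0$, the curve $\{V=h\}$ is a single closed orbit, and we call $T(h)$ its period. We use one nonelementary fact, proved by Waldvogel \cite{Wal} and Rothe \cite{Ro85}: \emph{$T$ is strictly increasing on $(0,\infty)$.}

The period is the derivative of the area of $\{V\le h\}$. If $P$ denotes the inverse of the analytic diffeomorphism $s\mapsto\operatorname{sgn}(s)\sqrt{2g(s)}$ of $\R$, this gives
\[
T(h)=\gamma^{-1/2}\int_0^{2\pi}P'\big(\sqrt{2h/\gamma}\,\cos\theta\big)P'\big(\sqrt{2h}\,\sin\theta\big)\,d\theta .
\]
The right-hand side is an even analytic function of $\sqrt h$. Thus $T$ is positive and analytic on $[0,\infty)$.

Given $L\ge2$, fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,L]$ and $\chi=0$ on $[L+1,\infty)$. Set
\[
F_s(X)=\chi(V(X))\,\Phi_s(X),\qquad S(h)=\int_0^h k\,T'(k)\,\chi(k+1)\,dk .
\]
Since $F_s=F_0\circ\Phi_s$, we have $\partial_sF_s=(b\cdot\nabla)F_s$.

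\begin{lemma}\label{flow}
There are $c,C>0$, $\nu\ge1$ and a bounded, $\frac12$-H\"older function $\Pi:[0,\infty)\to\R^2$, all depending on $L$, such that the following hold for all $\tau\ge1$ and $X,Y\in\R^2$.
\begin{enumerate}
\item[(i)] $|F_s|\le C$, $|DF_s|\le C\tau$ and $|D^2F_s|\le C\tau^2$ for $0\le s\le\tau$.
\item[(ii)] $|S(V(X))-S(V(Y))|\le\dfrac C\tau\big(|F_\tau(X)-F_\tau(Y)|+|X-Y|\big)+C\tau|X-Y|^2$.
\item[(iii)] $\big|\tau^{-1}\int_0^\tau F_s(X)\,ds-\Pi(V(X))\big|\le C/\tau$.
\item[(iv)] $|S(h)-S(k)|\ge c\min\{1,|h-k|\}^\nu$ for $h\ge0$ and $0\le k\le L-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each integer $j$ we have the identity $\Phi_s(X)=\Phi_{s-jT(V(X))}(X)$ on $\R^2$. We differentiate it with $j$ fixed, and at a given point of $\{V\le L+1\}$ we then choose $j=\lfloor s/T(V(X))\rfloor\le C\tau$. The time $s-jT$ is bounded, so (i) follows.

On $\{V\le L\}$, the same computation with $s=\tau$ gives
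\[
DF_\tau(X)\xi=-jT'(V)\,(\nabla V\cdot\xi)\,b(\Phi_\tau X)+O(|\xi|),\qquad j\ge\tau/T(L)-1 .
\]
There, $|b(\Phi_\tau X)|\ge cV(X)$. Also $0\le S'(h)\le hT'(h)$, and $S'=0$ on $[L,\infty)$. Hence
\[
|D(S\circ V)(X)\xi|\le C\tau^{-1}\big(|DF_\tau(X)\xi|+|\xi|\big)\quad\text{for all }X,\xi\in\R^2 .
\]
Take $\xi=Y-X$ and apply Taylor's formula to $S\circ V$ and to $F_\tau$. With (i), this gives (ii).

The function $X\mapsto\int_0^1F_{\theta T(V(X))}(X)\,d\theta$ is smooth, compactly supported and constant on the orbits. So it equals $\Pi(V(X))$ for some $\Pi$. Evaluating at $X=(0,P(\sqrt{2h}))$ shows that $\Pi$ is Lipschitz in $\sqrt h$. Now (iii) follows from periodicity.

Finally, $S$ is nondecreasing. On $[0,L-1]$, $S'(h)=hT'(h)$ has finitely many zeros, each of finite order. This gives (iv).
\end{proof}

\subsection{Flatness at large scales}

Let $R\ge1$, let $I$ be a compact interval of length $R^2$, and write
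\[
\av{w}=R^{-N-2}\int_I\int_{\R^N}w\,dx\,dt .
\]
We call a smooth function $\zeta(x,t)$ \emph{admissible} if $|\zeta|+R|\nabla\zeta|+R^2|\zeta_t|\le C_0$. Here $C_0$ is a large constant depending only on $N$.

\begin{lemma}\label{flat}
For each $M\ge1$ there are $C,\sigma>0$, independent of $R$, with the following property. Let $(u,v)$ be a positive solution in $\overline{B_{4R}}\times I$ with $\int_{B_{4R}}H\,dx\le MR^N$ for all $t\in I$. Let $\zeta$ be admissible and supported in $B_R\times I$, with $\int\zeta(x,t)\,dx=0$ for all $t$. Then
\[
|\av{\zeta H}|+|\av{\zeta G}|\le CR^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Constants may depend on $M$. We use Lemma~\ref{flow} with $L=2+2M/|B_1|$ and $\tau=R^{1/4}$. Testing \eqref{ent} with a spatial cut-off gives
\be\label{diss}
\av{\one_{B_{3R}}|\nabla X|^2}\le CR^{-2}.
\ee

\emph{Step 1: almost invariance under the flow.} Fix $y\in\R^N$ with $|y|\le R^{1/2}$. Set $Y(x,t)=X(x+y,t)$ and $Z=(X,Y)\in\R^4$. Let $\mathbf b(Z)=(b(X),b(Y))$. By \eqref{pq},
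\[
\partial_tZ_i=a_i(\Delta Z_i+|\nabla Z_i|^2)+\mathbf b_i(Z),\qquad a_i\in\{1,d\}.
\]
For $f\in C^2_b(\R^4)$, with partial derivatives $f_i$ and $f_{ij}$, this yields
\[
(\mathbf b\cdot\nabla f)(Z)=\partial_t[f(Z)]-\sum_ia_i\operatorname{div}(f_i\nabla Z_i)+\sum_{i,j}a_if_{ij}\nabla Z_i\cdot\nabla Z_j-\sum_ia_if_i|\nabla Z_i|^2 .
\]
Multiply by an admissible $\eta$ supported in $B_{2R}\times I$, integrate by parts, and use \eqref{diss}. We obtain
\be\label{inv}
|\av{\eta\,(\mathbf b\cdot\nabla f)(Z)}|\le C\|f\|_{C^2}R^{-2}.
\ee

\emph{Step 2: the amplitude is almost constant in space.} Take such an $\eta\ge0$ with $\eta=1$ on $B_R\times I$. By \eqref{diss},
\[
\av{\eta|X-Y|^2}\le C|y|^2R^{-2}\le CR^{-1}.
\]
The functions $f^s(X,Y)=|F_s(X)-F_s(Y)|^2$ satisfy $\partial_sf^s=\mathbf b\cdot\nabla f^s$, and $\|f^s\|_{C^2}\le C\tau^2$ for $0\le s\le\tau$. Integrating \eqref{inv} in $s$, we get
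\[
\av{\eta|F_\tau(X)-F_\tau(Y)|^2}\le C\av{\eta|X-Y|^2}+C\tau^3R^{-2}\le CR^{-1}.
\]
Lemma~\ref{flow}(ii) and the Cauchy-Schwarz inequality now give
\[
\av{\one_{B_R}|S(H(\cdot+y,\cdot))-S(H)|}\le C\big(\tau^{-1}R^{-1/2}+\tau R^{-1}\big)\le CR^{-3/4}.
\]
Any displacement between two points of $B_R$ splits into $\lceil2R^{1/2}\rceil$ equal steps of length at most $R^{1/2}$, and the intermediate points lie in $B_R$. Summing over the steps and averaging over the displacement, we find
\be\label{osc}
R^{-2N-2}\int_I\int_{B_R}\int_{B_R}|S(H(x,t))-S(H(x',t))|\,dx\,dx'\,dt\le CR^{-1/4}.
\ee

Let $\bar h(t)$ be the smallest median of $H(\cdot,t)$ on $B_R$. By Chebyshev's inequality, $\bar h\le L-2$. The number $S(\bar h(t))$ is a median of $S(H(\cdot,t))$, so it minimizes the mean absolute deviation. Hence \eqref{osc} gives $\av{\one_{B_R}|S(H)-S(\bar h)|}\le CR^{-1/4}$. By Lemma~\ref{flow}(iv) and Jensen's inequality, the function $\delta:=\min\{1,|H-\bar h|\}$ satisfies
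\be\label{delta}
\av{\one_{B_R}\delta}\le CR^{-2\sigma},\qquad\sigma:=\frac1{8\nu}.
\ee

\emph{Step 3: the averages of $p$ and $q$.} By \eqref{equiv}, \eqref{diss} and Poincar\'e's inequality, $\av{\one_{B_R}|X|^2}\le C$. The function $X-F_0(X)=(1-\chi(H))X$ vanishes unless $\delta=1$. Thus \eqref{delta} gives
\[
|\av{\zeta X}-\av{\zeta F_0(X)}|\le CR^{-\sigma}.
\]
Applying \eqref{inv} to the components of $F_s$, we get $|\av{\zeta F_s(X)}-\av{\zeta F_0(X)}|\le C\tau^3R^{-2}$ for $0\le s\le\tau$. We average in $s$ and use Lemma~\ref{flow}(iii):
\[
|\av{\zeta F_0(X)}-\av{\zeta\,\Pi(H)}|\le CR^{-1/4}.
\]
Since $\zeta$ has zero spatial mean,
\[
|\av{\zeta\,\Pi(H)}|=|\av{\zeta\,(\Pi(H)-\Pi(\bar h))}|\le C\av{\one_{B_R}\delta^{1/2}}\le CR^{-\sigma}.
\]
Altogether, $|\av{\zeta X}|\le CR^{-\sigma}$.

\emph{Step 4: the averages of $u$ and $v$.} Multiply \eqref{pq} by $\zeta$ and integrate by parts. With \eqref{diss} and $\int_{B_R}|X|\,dx\le CR^N$, we obtain
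\[
|\av{\zeta(u-1)}|+|\av{\zeta(v-1)}|\le CR^{-2}.
\]
Both $H$ and $G$ are linear combinations of $u-1$, $v-1$, $p$ and $q$, so the lemma follows.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:mv} and \ref{th:bdd}}

\begin{proof}[Proof of Theorem~\ref{th:mv}]
Let $(x_0,t_0)=(0,0)$. Fix $0\le\psi\in C_c^\infty(B_1)$ with $\int\psi=1$ and $\psi>0$ on $\overline{B_{1/2}}$. Set
\[
\psi_r=r^{-N}\psi(\cdot/r),\qquad R_j=8^{-j}R/2,\qquad A_j=\sup_{-2R_j^2\le t\le0}\int H\psi_{R_j}\,dx .
\]
By assumption $A_0,A_1\le C_1M$. Put $M'=C_1M+1$. We claim that there are $C_2,\sigma>0$, depending only on $M,N,d,\gamma$, such that
\be\label{step}
j\ge1,\quad R_j\ge1,\quad A_{j-1}\le M'\quad\Longrightarrow\quad A_{j+1}\le A_j+C_2R_j^{-\sigma}.
\ee

Write $r=R_j$, take $t_1\in[-2R_{j+1}^2,0]$, and let $I=[t_1-r^2,t_1]\subset[-2r^2,0]$. Since $A_{j-1}\le M'$, we have $\int_{B_{4r}}H\,dx\le CM'r^N$ for $t\in I$. We test \eqref{ent} with
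\[
\Gamma=(1-\theta)\psi_r+\theta\psi_{r/8},\qquad\theta=1+(t-t_1)/r^2 .
\]
This gives
\[
\int H(x,t_1)\psi_{r/8}\,dx\le A_j+\int_I\int(H\Gamma_t+G\Delta\Gamma)\,dx\,dt .
\]
The functions $r^{N+2}\Gamma_t$ and $r^{N+2}\Delta\Gamma$ are admissible at scale $r$ and have zero spatial mean. So \eqref{step} follows from Lemma~\ref{flat}.

Choose $r_0\ge16$ with $C_2r_0^{-\sigma}\le1-8^{-\sigma}$, and let $k$ be the first index with $R_k<r_0$. If $k=0$, then $\int_{B_1}H\,dx\le M(2r_0)^N$ for $t\in[-1,0]$. Suppose that $k\ge1$. Since $\sum_{j<k}C_2R_j^{-\sigma}\le1$, an induction based on \eqref{step} gives $A_j\le M'$ for all $j\le k$. As $2\le R_k<r_0$, we get $\int_{B_1}H\,dx\le CM'r_0^N$ for $t\in[-1,0]$. In both cases Lemma~\ref{unit} concludes the proof.
\end{proof}

For the rest of the paper we use the weight
\be\label{omega}
\omega(x)=\exp\Big(-\sqrt{1+|x-x_0|^2/R^2}\Big),\qquad|\nabla\omega|\le\frac\omega R,\quad|\Delta\omega|\le\frac{(N+1)\omega}{R^2}.
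\ee

\begin{proof}[Proof of Theorem~\ref{th:bdd}]
By \eqref{crude} and scalar comparison, $H$ is bounded on finite time intervals, and $H\le C(M)$ for $t\le2$. Let $t_0\ge2$, $x_0\in\R^N$ and $R^2=t_0/2$. By \eqref{ent}, \eqref{equiv} and \eqref{omega},
\[
\frac d{dt}\int H\omega\,dx\le CR^{-2}\int H\omega\,dx .
\]
Hence $\int_{B_R(x_0)}H\,dx\le C(M)R^N$ for $0\le t\le t_0$, and Theorem~\ref{th:mv} applies.
\end{proof}

\section{Spreading dynamics: the location of the front}

Let $t_*$ be a large constant, such that $m(s)\ge s$ and $1\le m'(s)\le2$ for $s\ge t_*$. We work with one of the two \emph{front coordinates}
\be\label{z}
z(x,t)=|x|-m(t+t_*)\quad(t\ge0),\qquad z(x,t)=x\cdot\bfe-2t\quad(t\in\R),
\ee
where $|\bfe|=1$. We call them radial and planar; the planar one is needed in \S5. Both are $1$-Lipschitz in $x$ and satisfy $-2\le z_t\le-1$. We also fix $\rho\ge3$ and $\phi\in C_c^\infty(B_\rho)$, depending only on $N$, with
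\[
\int\phi^2\,dx=1,\qquad\int|\nabla\phi|^2\,dx\le\frac12 .
\]

\subsection{Barriers for the prey}

Let $z$ be radial. For $a\ge0$, set $s=t+t_*$, $y=z-a$ and
\[
U_\pm=e^{-y-y^2/(4s)}\,Y_\pm,\qquad Y_\pm=y\mp\Xi,\qquad\Xi=s^{-1/4}y-2y^{1/4}-s^{-4/3}y^3 .
\]

\begin{lemma}\label{barrier}
If $t_*\ge t_*(N)$, the following hold in the region $1\le y\le s^{4/5}$.
\begin{enumerate}
\item[(i)] If $a=0$, then $U_+>0$ and $(\partial_t-\Delta-1)U_+\ge0$.
\item[(ii)] For every $a\ge0$, we have $(\partial_t-\Delta-1)U_-\le-\frac1{16}y^{-3}U_-$ wherever $U_->0$. Moreover $U_-\le1$, $U_-<0$ for $y\in\{1,s^{4/5}\}$, and $U_-\ge c$ for $4\le y\le4+2\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $U=e^{-y-y^2/(4s)}Y(y,s)$, we compute
\[
e^{y+y^2/(4s)}(\partial_t-\Delta-1)U=\mathcal LY+\beta\Big(Y_y-\frac y{2s}Y\Big)-\Big(\beta-\frac3{2s}\Big)Y,
\]
where
\[
\mathcal L=\partial_s-\partial_y^2+\frac ys\partial_y-\frac1s,\qquad\beta=\frac3{2s}+(N-1)\Big(\frac1{2s}-\frac1{|x|}\Big).
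\]
Since $|x|=m(s)+a+y$, we have $|\beta|\le C/s$ and $\beta-\frac3{2s}\ge-Cs^{-2}\ln s$, uniformly in $a\ge0$. If $a=0$, we also have $\beta-\frac3{2s}\le Cs^{-2}y$. Next, $\mathcal Ly=0$ and
\[
\mathcal L\Xi=-\tfrac38y^{-7/4}-\tfrac14s^{-5/4}y-\tfrac23s^{-7/3}y^3+\tfrac32s^{-1}y^{1/4}+6s^{-4/3}y .
\]

Put $\Theta=y^{-7/4}+s^{-5/4}y+s^{-7/3}y^3$. We claim that, as $s\to\infty$ and uniformly for $1\le y\le s^{4/5}$,
\be\label{small}
s^{-1}y^{1/4}+s^{-4/3}y+s^{-1}|\partial_yY_\pm|+s^{-2}(y+\ln s)|Y_\pm|=o(\Theta).
\ee
The term $s^{-1}y^{1/4}$ is $o(y^{-7/4})$ for $y\le s^{2/5}$, and $o(s^{-5/4}y)$ for $y\ge s^{2/5}$. For the other terms, use
\[
|\partial_yY_\pm|\le C(1+s^{-4/3}y^2),\qquad|Y_\pm|\le C(y+s^{-4/3}y^3),\qquad\Theta\ge s^{-43/24}y^2 ,
\]
the last inequality being the one between arithmetic and geometric means. This proves \eqref{small}.

For large $t_*$, it follows that $e^{y+y^2/(4s)}(\partial_t-\Delta-1)U_+\ge\Theta/8$ if $a=0$. Likewise $e^{y+y^2/(4s)}(\partial_t-\Delta-1)U_-\le-\Theta/8$ wherever $Y_->0$. Since $Y_-\le2y$, both differential inequalities follow. The other statements are read off from the formula for $Y_\pm$; note that $y-2y^{1/4}>1.1$ for $y\ge4$.
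\end{proof}

\subsection{Survival of the predator}

In this subsection and the next, $z$ is either coordinate in \eqref{z}, and $(u,v)$ is a bounded positive solution on $\R^N$ over the time interval considered. Constants depend only on $N,d,\gamma$.

The first lemma says that the predator must follow the prey. Otherwise the prey would grow too fast behind its front.

\begin{lemma}\label{follow}
Let $\ell\ge\rho$ and $h\ge\rho$. Suppose that, for $t_0-40h\le t\le t_0$,
\[
u\ge e^{-h}\ \text{ where }|z-\ell|\le\rho,\qquad u\le e^{h+|z-\ell|/20}\ \text{ everywhere}.
\]
Then $v(x_0,t_0)\ge e^{-Ch}$ whenever $|z(x_0,t_0)-\ell|\le\rho$.
\end{lemma}

\begin{proof}
Let $\tau=20h$ and $t_1=t_0-2\tau$. Choose $x_1$ with $z(x_1,t_1)=\ell$ and $|x_1-x_0|\le4\tau+\rho$, and put $\phi_1=\phi(\cdot-x_1)$. By \eqref{pq},
\[
\frac d{dt}\int p\,\phi_1^2\,dx\ge-\int|\nabla\phi_1|^2\,dx+1-\int v\phi_1^2\,dx\ge\frac12-\int v\phi_1^2\,dx .
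\]
On $B_\rho(x_1)$ we have $p\ge-h$ at time $t_1$, and $p\le h+(\rho+2\tau)/20$ at time $t_1+\tau$. Therefore
\[
\int_{t_1}^{t_1+\tau}\int v\phi_1^2\,dx\,dt\ge\frac\tau2-2h-\frac{\rho+2\tau}{20}\ge\frac\tau4 .
\]
So $\int_{B_\rho(x_1)}v(x,t_2)\,dx\ge c$ for some $t_2\in[t_1,t_1+\tau]$. Since $v_t\ge d\Delta v-\gamma v$ and $\tau\le t_0-t_2\le2\tau$, the heat kernel gives
\[
v(x_0,t_0)\ge c\,\tau^{-N/2}\exp\Big(-2\gamma\tau-\frac{(4\tau+2\rho)^2}{4d\tau}\Big)\ge e^{-Ch}.\qedhere
\]
\end{proof}

\subsection{Estimates behind the front}

We now show that a bound on $H$ in a strip moving with the front controls $H$ behind the strip.

\begin{lemma}\label{wake}
There are $C,R_*\ge1$ with the following property. Let $\ell\in\R$ and $t_1\le t_0$, with $m(t_1+t_*)+\ell\ge1$ in the radial case. Suppose that, for $t_1\le t\le t_0$, $H$ is bounded on $\{z\le\ell+1\}$ and $H\le h$ on $\{\ell\le z\le\ell+1\}$. If $R\ge R_*$ and $R^2\ge\ell-z(x_0,t_0)$, then
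\[
\int_{B_R(x_0)\cap\{z(\cdot,t_0)\le\ell\}}H(x,t_0)\,dx\le ChR^N+C\int_{\{z(\cdot,t_1)\le\ell+1\}}H(x,t_1)\,e^{-\frac{|x-x_0|}{2R}}\,dx .
\]
\end{lemma}

\begin{proof}
Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. With $\omega$ as in \eqref{omega}, set $E(t)=\int H\,\theta(z-\ell)\,\omega\,dx$. The derivatives of $\theta(z-\ell)$ are bounded and supported in the strip. So \eqref{ent} and \eqref{equiv} give
\[
E'\le C_1R^{-2}E+Ch\int_{\{\ell\le z(\cdot,t)\le\ell+1\}}\omega\,dx .
\]
If $t\le t_0$ and $z(x,t)\le\ell+1$, then
\[
t_0-t\le z(x_0,t)-z(x_0,t_0)\le|x-x_0|+1+R^2 .
\]
For $R\ge R_*:=\max\{1,2C_1\}$, such points satisfy
\[
e^{C_1(t_0-t)/R^2}\omega(x)\le Ce^{-|x-x_0|/(2R)}.
\]
Each $x$ belongs to the strip during a time of at most $1$. Gronwall's lemma and Fubini's theorem give the result.
\end{proof}

Given $\ell$, we say that $(W_M)$ holds at time $t$ if
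\[
\int_{B_R(x_0)\cap\{z(\cdot,t)\le\ell\}}H(x,t)\,dx\le MR^N
\]
for all $x_0\in\R^N$ and $R\ge R_*$ such that $R^2\ge\ell-z(x_0,t)$.

\begin{lemma}\label{point}
Let $M\ge1$ and $\delta:=\ell-z(x_0,t_0)\ge3$.
\begin{enumerate}
\item[(i)] If $(W_M)$ holds on $[t_0-1,t_0]$, then $H(x_0,t_0)\le C(M\delta^{N/2})^{1+N/2}$.
\item[(ii)] If $(W_M)$ holds on $[t_0-\delta/3,t_0]$, then $H(x_0,t_0)\le\Psi(3^NR_*^NM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=1$ in (i) and $r=\sqrt{\delta/3}$ in (ii). Since $r+2r^2\le\delta$, the cylinder $B_r(x_0)\times[t_0-r^2,t_0]$ lies in $\{z\le\ell\}$. Also $\ell-z(x_0,t)\le\delta$ for $t\le t_0$. Taking $R=R_*\sqrt\delta$ in $(W_M)$, we get
\[
\int_{B_r(x_0)}H\,dx\le MR_*^N\delta^{N/2}\quad\text{for }t\in[t_0-r^2,t_0].
\]
Now (i) follows from Lemma~\ref{unit}, and (ii) from Theorem~\ref{th:mv}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:front}}

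We use the radial coordinate. We take $t_*$ as in Lemma~\ref{barrier}, and so large that $u_0=v_0=0$ where $z(\cdot,0)\ge0$. Note that $m(t+t_*)-m(t)$ is bounded for $t\ge1$.

Fix $\bar t\ge2$, and let $K\ge3$ be any number such that
\be\label{K}
u+v\le Ke^{|z|/20}\quad\text{for }0\le t\le\bar t .
\ee
Such a $K$ exists by \eqref{crude}. Put $\Lambda=\ln K$. In Steps 1--4, $t\le\bar t$, and the constants depend on the data but not on $\bar t$ or $K$. We shall show that \eqref{K} implies the same bound with a power of $\Lambda$ in place of $K$.

\emph{Step 1: upper bounds ahead of the front.} Let $\operatorname{supp}u_0\subset B_{R_0}$. Since $u_t\le\Delta u+u$, we have $u\le Ce^{2t-|x|}$, and
\[
u\le Ct^{-N/2}e^{t-(|x|-R_0)^2/(4t)}\quad\text{for }|x|\ge R_0 .
\]
Take $a=0$ in $U_+$. On $z=s^{4/5}$, the second bound gives $u\le Cs\,e^{-z-z^2/(4s)}$ for $t\ge1$, while $Y_+\ge s^{16/15}$. Thus $u\le CU_+$ there, and this is clear for $t\le1$. On $z=1$, \eqref{K} gives $u\le CKU_+$. By Lemma~\ref{barrier}(i) and comparison,
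\be\label{up}
u\le CKU_+\le CKze^{-z}\quad\text{for }1\le z\le s^{4/5}.
\ee
For $z\ge s^{4/5}$, the bound $u\le Ce^{2t-|x|}$ gives $u\le Ce^{-z/2}$. Hence $u\le CKe^{-z/2}$ for $z\ge1$, and $u\le1/2$ for $z\ge z_0:=C\Lambda$.

In $\{z\ge z_0\}$ we have $v_t\le d\Delta v$, and $e^{-\mu z}$ is a supersolution because $d\mu\le1\le m'$. So $v\le Ke^{z_0/20}e^{-\mu(z-z_0)}$ there. With \eqref{K}, we conclude that
\be\label{decay}
u+v\le e^{C\Lambda-\mu z}\quad\text{for }z\ge0 .
\ee
We can therefore choose $a\in[\Lambda,C\Lambda]$ such that
\be\label{a}
u+v\le1\ \text{ for }z\ge a,\qquad v\le\tfrac1{16}(z-a)^{-3}\ \text{ for }z\ge a+1 .
\ee
We set $\ell=a+4+\rho$.

\emph{Step 2: lower bounds in a strip.} Comparison with heat equations on $[0,1]$ gives
\be\label{t1}
ce^{-C|x|^2}\le u(x,1),\,v(x,1)\le C .
\ee
By \eqref{a} and Lemma~\ref{barrier}(ii), $U_-$ is a subsolution of $w_t=\Delta w+(1-v)w$ wherever it is positive. At $t=1$, the region $1\le y\le s^{4/5}$ lies in $\{|x|\le C\Lambda\}$. By \eqref{t1} and comparison,
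\be\label{low}
u\ge e^{-C\Lambda^2}U_-\quad\text{for }1\le z-a\le s^{4/5},\ t\ge1 .
\ee
So there is $h=C\Lambda^2\ge\rho$ such that, for $t\ge1$, we have $u\ge e^{-h}$ on $\{|z-\ell|\le\rho\}$ and $u\le e^{h+|z-\ell|/20}$ everywhere.

By Lemma~\ref{follow}, $v\ge e^{-C\Lambda^2}$ on $\{|z-\ell|\le\rho\}$ for $t\ge1+40h$. For $1\le t\le1+40h$, the same bound follows from
\[
v(x,t)\ge c\,t^{-N/2}e^{-\gamma t-C(1+|x|^2)/t},
\]
since $|x|\le2t+C\Lambda$ in the strip. Together with \eqref{a}, this gives
\be\label{strip}
H\le C\Lambda^2\quad\text{for }|z-\ell|\le\rho,\ t\ge1 .
\ee

\emph{Step 3: averages behind the front.} By \eqref{t1}, $H(\cdot,1)\le C\Lambda^2$ on $\{z\le\ell+1\}$. By \eqref{strip} and Lemma~\ref{wake}, $(W_M)$ holds for $1\le t\le\bar t$ with $M=C\Lambda^2$.

\emph{Step 4: a bound on $K$.} For $t\le2$ we have $u+v\le C$, and for $z\ge\ell-3$ we have $u+v\le1$. At all other points, Lemma~\ref{point}(i) and \eqref{equiv} give
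\[
u+v\le C\big(\Lambda^2(\Lambda+|z|)^{N/2}\big)^{1+N/2}\le C\Lambda^Ce^{|z|/20}.
\]
If $K$ is the smallest number in $[3,\infty)$ satisfying \eqref{K}, we conclude that $K\le C(\ln K)^C$. Hence this number is bounded independently of $\bar t$.

\emph{Step 5: conclusion.} By Step 4, every sufficiently large $K$ satisfies \eqref{K} for all $t\ge0$. Fix such a $K$. Then \eqref{up}--\eqref{strip} and $(W_M)$ hold for all $t\ge1$.

At any point, $\delta=\ell-z\le2t+C$, so that $t-\delta/3\ge1$ when $t$ is large. By Lemma~\ref{point}(ii) and \eqref{strip}, $H$ is bounded on $\{z\le\ell\}$ for large $t$. For $t\geq1$ in a bounded interval, it is bounded there by continuity. With \eqref{decay}, this proves the upper bound of the theorem. Since $\ell\ge\ln K$ and $K$ is arbitrarily large, it also proves the lower bound. \qed

\section{Permanence}

To make the constants independent of the data, we repeat the previous argument for the entire solutions seen from the front. These can be normalized by their decay at infinity.

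Let $z=x\cdot\bfe-2t$. We call a bounded positive solution $(u,v)$ on $\R^N\times\R$ a \emph{critical front} if
\begin{enumerate}
\item[(F1)] $H$ is bounded on $\{z\le A\}$ for every $A$;
\item[(F2)] $v=O(e^{-\mu z})$ and $u=O((1+z)e^{-z})$ on $\{z\ge0\}$.
\end{enumerate}
Set $W=e^zu$. In the moving frame $x-2t\bfe$, in which $z$ is one of the Cartesian coordinates, $W$ satisfies
\be\label{W}
W_t-\Delta W=-vW .
\ee

\subsection{A universal bound for critical fronts}

\begin{lemma}\label{alpha}
For every critical front there is $\alpha\ge0$ such that $W-\alpha z$ is bounded on $\{z\ge0\}$.
\end{lemma}

\begin{proof}
We work in the moving frame. By (F2), $vW\le Ce^{-\mu z/2}$ for $z\ge0$. Let $W_n$ be the bounded solution of $\partial_tW_n-\Delta W_n=-vW$ in $\{z>0,\ t>-n\}$, with $W_n=W$ on $z=0$ and $W_n=0$ at $t=-n$. The barriers $\pm C(2-e^{-\mu z/2})$ bound $W_n$ uniformly in $n$. So a subsequence converges to a bounded solution $W_\infty$ defined for all times.

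The difference $W-W_\infty$ solves the heat equation, vanishes on $z=0$, and is $O(1+z)$. Its odd extension is an entire solution of the heat equation. By interior estimates its gradient is bounded, hence constant by Liouville's theorem. Thus $W-W_\infty=\alpha z$, and $\alpha\ge0$ because $W>0$.
\end{proof}

\begin{lemma}\label{univ}
There is $h_*=h_*(N,d,\gamma)\ge1$ such that every critical front with $\alpha>0$ satisfies
\[
u+v\le h_*\ \text{ everywhere},\qquad H\le h_*\ \text{ on }\{z\le\ln\alpha\}.
\]
\end{lemma}

\begin{proof}
Replacing $z$ by $z-\ln\alpha$, which amounts to a translation in $x$, we may assume that $\alpha=1$. In this proof, constants depend only on $N,d,\gamma$.

We use the following form of the maximum principle. If $w$ is a subsolution of the heat equation in $\{z>a\}$ for all $t\in\R$, bounded above and nonpositive on $z=a$, then $w\le0$. To see this, compare $w$ with a multiple of $\operatorname{erf}\big((z-a)/(2\sqrt{t-t_1})\big)$ and let $t_1\to-\infty$.

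Let $K$ be the smallest number in $[3,\infty)$ such that $u+v\le Ke^{|z|/20}$ everywhere, and put $\Lambda=\ln K$. By \eqref{W} and Lemma~\ref{alpha}, the principle applies to $W-z-K$ in $\{z>0\}$. Thus
\[
W\le z+K,\qquad u\le2Ke^{-z/2}\qquad\text{for }z\ge0 .
\]
In particular $u\le1/2$ for $z\ge z_0:=2\ln(4K)$. In this region we compare $v$, for $t\ge t_1$, with the supersolution
\[
Ke^{z_0/20}e^{-\mu(z-z_0)}+\|v\|_\infty e^{-\gamma(t-t_1)/2},
\]
and we let $t_1\to-\infty$. As a result, $u+v\le e^{C\Lambda-\mu z}$ for $z\ge0$.

Choose $a\in[\Lambda,C\Lambda]$ such that
\[
u+v\le1,\qquad vW\le\tfrac14\mu^2e^{-\mu(z-a)/2}\qquad\text{for }z\ge a .
\]
By \eqref{W} and Lemma~\ref{alpha}, the function $z-a-1+e^{-\mu(z-a)/2}-W$ is a bounded subsolution of the heat equation in $\{z>a\}$. It is negative on $z=a$. Hence $W\ge z-a-1$ for $z\ge a$.

Let $\ell=a+4+\rho$. We have shown that $u\ge e^{-C\Lambda}$ on $\{|z-\ell|\le\rho\}$. By Lemma~\ref{follow}, the same is true of $v$, so $H\le C\Lambda$ in this strip. We apply Lemma~\ref{wake} and let $t_1\to-\infty$. By (F1), its last integral tends to $0$. Hence $(W_M)$ holds at all times with $M=C\Lambda$.

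As in Step 4 above, Lemma~\ref{point}(i) gives $K\le C(\ln K)^C$. So $K$, $\ell$ and $M$ are bounded in terms of $N,d,\gamma$. By Lemma~\ref{point}(ii) and the bound in the strip, $H\le C$ on $\{z\le\ell\}$. Since $u+v\le1$ for $z\ge\ell$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th:perm}}

Let $(u,v)$ be as in Theorem~\ref{th:front}, with the radial coordinate $z$, and fix $K$ as in Step 5 of \S4.4. Consider a sequence with $t_n\to\infty$ and $z(x_n,t_n)=0$. By Theorem~\ref{th:front} and parabolic estimates, along a subsequence, $x_n/|x_n|\to\bfe$ and $(u,v)(\cdot+x_n,\cdot+t_n)$ converges locally uniformly to an entire solution. Moreover,
\[
z(x+x_n,t+t_n)\to x\cdot\bfe-2t .
\]
The limit satisfies (F1) by Theorem~\ref{th:front}, and (F2) by \eqref{up} and \eqref{decay}. So it is a critical front. Passing to the limit in \eqref{up} and \eqref{low}, we see that its coefficient satisfies $\alpha>0$ and $|\ln\alpha|\le A_0$. Here $A_0$ depends on the data but not on the sequence.

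Set $\ell=-A_0-1$. We claim that there is $t_1\ge1$ such that, for $t\ge t_1$,
\be\label{final}
H\le h_*+1\ \text{ on }\{\ell-3\le z\le\ell+1\},\qquad u+v\le h_*+1\ \text{ on }\{z\ge\ell-3\}.
\ee
Otherwise one of these bounds fails at points $(x_n',t_n)$ with $t_n\to\infty$. By \eqref{decay}, $z(x_n',t_n)$ is bounded. Take $x_n$ on the ray through $x_n'$ with $z(x_n,t_n)=0$. The corresponding limit contradicts Lemma~\ref{univ}. This proves \eqref{final}.

We may assume that $m(t_1+t_*)+\ell\ge1$, and we apply Lemma~\ref{wake} from the time $t_1$, with $h=h_*+1$. Its last integral is over a fixed ball. So the last term is at most $C'e^{-|x_0|/(2R)}$, where $C'$ depends on the data and on $t_1$.

This term is at most $R^N$ for all large $t_0$, uniformly in the allowed $x_0$ and $R$. Indeed, this is clear if $R^N\ge C'$. Otherwise $R$ is bounded, and
\[
|x_0|\ge m(t_0+t_*)+\ell-R^2\to\infty\quad\text{as }t_0\to\infty .
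\]
Therefore $(W_{M_*})$ holds for all $t$ beyond some $t_2$, with $M_*=C(h_*+1)+1$. This constant depends only on $N,d,\gamma$.

Finally, $\delta=\ell-z\le2t+O(1)$ at every point, so that $t-\delta/3\ge t_2$ for large $t$. By Lemma~\ref{point}(ii) and \eqref{final},
\[
H\le\max\big\{h_*+1,\ \Psi(3^NR_*^NM_*)\big\}\quad\text{on }\{z\le\ell\}
\]
for all large $t$. The right-hand side does not depend on the data. Together with the second bound in \eqref{final}, and since $m(t+t_*)-m(t)$ is bounded, this proves Theorem~\ref{th:perm}. \qed

\end{document}
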